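\documentclass[leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[A sharp lower bound for every nodal set]{A sharp lower bound for the nodal set of every Dirichlet or Neumann eigenfunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact smooth Riemannian manifold, we bound the nodal volume of a sign-changing Dirichlet or Neumann eigenfunction $\phi$ from below by the integral of $|\nabla^2\phi/\phi|^{1/2}$. This implies the lower bound in Yau's conjecture, and it is sharp up to a constant for every such eigenfunction. We also prove a local lower bound which is linear in the doubling index.
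\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\ge2$, whose boundary is smooth and may be empty. We consider real solutions $\phi\not\equiv0$ of
\[
	-\Delta\phi=\lam\phi,\qquad \lam>0,
\]
which satisfy either the Dirichlet or the Neumann condition on $\partial M$. The nodal set is
\[
	Z=\{x\in M\setminus\partial M:\phi(x)=0\},
\]
and its size is measured by the $(n-1)$-dimensional Hausdorff measure $\HH$. We assume that $Z$ is not empty, which excludes only the first Dirichlet eigenfunction. Let $\nabla^2\phi$ be the Hessian of $\phi$, and put
\[
	I(\phi)=\int_M\bigg(\frac{|\nabla^2\phi|}{|\phi|}\bigg)^{1/2}dV.
\]
The constant implied by the symbol $\lesssim$ depends only on $(M,g)$.

\begin{Theorem}\label{main}
For every Dirichlet or Neumann eigenfunction as above,
\[
	I(\phi)\lesssim\HH(Z).
\]
This bound always has the correct order, since also
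\[
	\HH(Z)\lesssim I(\phi).
\]
\end{Theorem}

The trace of $\nabla^2\phi$ is $-\lam\phi$, so the integrand in $I(\phi)$ is at least $n^{-1/4}\lam^{1/2}$ wherever $\phi\ne0$. Theorem \ref{main} therefore contains the estimate
\begin{equation}\label{yau}
	\lam^{1/2}\lesssim\HH(Z).
\end{equation}

Yau conjectured that $\HH(Z)$ is comparable to $\lam^{1/2}$. For real analytic manifolds with boundary this is a theorem of Donnelly and Fefferman \cite{DF}. For smooth manifolds with boundary, Ariturk \cite{A} proved $\lam^{(5-2n)/6}\lesssim\HH(Z)$ in the Neumann case, and in the Dirichlet case if $n\le3$. He also obtained the exponent $(3-n)/4$ in the Dirichlet case if $n\le4$ and the boundary is strictly concave. These results followed work on closed manifolds by Sogge and Zelditch \cite{SZ}, Colding and Minicozzi \cite{CM}, and Hezari and Sogge \cite{HS}. Logunov \cite{L} later proved \eqref{yau} on closed manifolds. His argument is local, so for large $\lam$ it also applies when there is a boundary.

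The analytic case shows that \eqref{yau} is the best general bound in terms of $\lam$ alone. However, according to the recent preprints \cite{O1,O2}, it does not always give the size of $Z$. In \cite{O2}, a smooth metric on $S^4\times S^1$ is constructed for which $\HH(Z)$ grows faster than $\lam^{1/2+\eps_0}$ along a sequence of eigenfunctions, for a fixed $\eps_0>0$. Multiplying these by $\sin t$ or $\cos t$ gives Dirichlet and Neumann examples on $S^4\times S^1\times[0,\pi]$. On such examples the lower bound of Theorem \ref{main} exceeds \eqref{yau} by a power of $\lam$. Our proofs do not depend on these constructions. Integral expressions for $\HH(Z)$ go back to Dong \cite{D}, whose exact formula has a signed integrand and leads to upper bounds. In $I(\phi)$ there is no cancellation.

We also prove a local lower bound, valid up to the boundary. Let $B(x,r)$ be the metric ball in $M$, and define the doubling index
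\[
	\beta(x,r)=\log\frac{\sup_{B(x,2r)}|\phi|}{\sup_{B(x,r)}|\phi|}.
\]

\begin{Theorem}\label{local}
There is $r_0>0$, depending only on $(M,g)$, such that for all $x\in M$ and $0<r\le r_0$,
\[
	r^{n}\lam^{1/2}+r^{n-1}\beta(x,r)\lesssim\HH\big(Z\cap B(x,3r)\big)+r^{n-1}.
\]
\end{Theorem}

As in \cite{A}, we treat the boundary by reflection, which produces a metric that is only Lipschitz. So we study weak solutions of
\begin{equation}\label{eq}
	\dv(A\nabla u)=0,\qquad A=A^{\mathsf T},\quad \Lambda^{-1}\le A\le\Lambda,\quad |A(x)-A(y)|\le\Lambda|x-y|.
\end{equation}

\begin{Theorem}\label{pde}
Let $u\not\equiv0$ solve \eqref{eq} in the ball $B(0,3)\subset\R^n$. There is $C=C(n,\Lambda)$ such that
\[
	\log\frac{\sup_{B(0,2)}|u|}{\sup_{B(0,1)}|u|}\le C\,\HH(\{u=0\})+C.
\]
If $u(0)=0$, then $\HH(\{u=0\})\ge1/C$, so the additive constant can be dropped.
\end{Theorem}

For harmonic functions, the last assertion is Nadirashvili's conjecture, proved in \cite{L}. See Li, Wang, and Ying \cite{LWY} for more general equations. Logunov, Priya, and Sartori \cite{LPS} bounded the nodal volume of a harmonic function from below by the power $1-\eps$ of the doubling index, and recorded the linear bound as a conjecture. Wang \cite{W} recently proved that conjecture. His proof uses holomorphic extension, and his result concerns only the Euclidean Laplacian. Theorem \ref{pde} gives the linear bound without analyticity.

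Several ideas below come from \cite{L} and \cite{LPS}: doubling indices on cubes, the passage to regions of stable growth, and the logarithmic gain given by monotonicity of the doubling index. The new point is to sum over the cubes of large index at all scales at once, with the square root of the index as a weight. We show that cubes of bounded index carry at least half of this sum. This allows us to compare the same sum with both $\HH(Z)$ and $I(\phi)$. We do not use the nodal lower bounds of \cite{L,LPS,W}. We do use the propagation of smallness of Logunov and Malinnikova \cite{LM}, which rests on Logunov's combinatorial method.

\section{Proofs}

All cubes are half-open, with sides parallel to the axes. The side length of $Q$ is $\ell(Q)$, and $tQ$ is the concentric cube of side $t\ell(Q)$. Set
\[
	Q_0=[0,1)^n,\qquad K=12n+1,\qquad L=30K.
\]
Until the proof of Theorem \ref{pde}, the function $u\not\equiv0$ solves \eqref{eq} in a neighborhood of the closure of $L^2Q_0$. Positive constants $c,C$ depend only on $n$ and $\Lambda$, unless a further dependence is shown. Write
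\[
	m(E)=\log\sup_E|u|.
\]
Dilating a cube of side at most one to unit size preserves \eqref{eq}, and we do this freely.

Besides Harnack's inequality and the interior $C^{1,1/2}$ estimate \cite[Chapter 8]{GT}, we need three known facts about nonzero solutions of \eqref{eq}.

First, $u$ vanishes only to finite order, and its doubling index $\beta(z,r)=m(B(z,2r))-m(B(z,r))$ is almost monotone. That is, if $B(z,4r)\subset L^2Q_0$, then
\begin{equation}\label{mono}
	\beta(z,s)\le C\beta(z,r)+C\qquad\text{for }0<s\le r/2.
\end{equation}
This follows from Garofalo and Lin \cite{GL}; see \cite[Section 2.3]{LM}.

Second, the set $\{u=|\nabla u|=0\}$ has Hausdorff dimension at most $n-2$, by Hardt and Simon \cite{HaSi}.

Third, there is $\gamma=\gamma(n,\Lambda)\in(0,1)$ with the following property \cite[Theorem 2.1]{LM}. If $R$ is a cube with $3R\subset L^2Q_0$, and $F\subset R$ is measurable with $|F|\ge|R|/2$, then
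\begin{equation}\label{prop}
	m(R)\le\gamma\,m(F)+(1-\gamma)\,m(3R)+C.
\end{equation}

By a dyadic cube we mean one of side at most one which lies in $(L+1)Q_0$. For such a cube, define
\[
	N(Q)=\sup\big\{m(3P)-m(P):P\subset Q\text{ dyadic}\big\}.
\]
Then $N(P)\le N(Q)$ when $P\subset Q$. Also,
\begin{equation}\label{step}
	m(P')\le m(P)+N(P)\qquad\text{whenever }P'\subset3P.
\end{equation}
This applies if $P'$ is the parent of $P$, or if $P'$ touches $P$ and is not larger than $P$.

\begin{Lemma}\label{log}
If $P$ is dyadic, $t\ge K$, and $2tP\subset L^2Q_0$, then
\[
	N(P)\le C_0\bigg(1+\frac{m(tP)-m(P)}{\log t}\bigg),
\]
where $C_0=C_0(n,\Lambda)\ge1$.
\end{Lemma}

\begin{proof}
Let $P'\subset P$ be dyadic with center $z$, and put $r=3\sqrt n\,\ell(P)$. Comparing with the ball inscribed in $P'$ and the ball circumscribed about $3P'$, we bound $m(3P')-m(P')$ by a sum of at most $C$ terms $\beta(z,s)$ with $s\le r/2$. Let $q$ be the largest integer with $2^qr\le(t-1)\ell(P)/2$. Then $q\ge1$ and $q\ge c\log t$. Since $P\subset B(z,r)$ and $B(z,2^qr)\subset tP$,
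\[
	\sum_{j=0}^{q-1}\beta(z,2^jr)\le m(tP)-m(P).
\]
Now apply \eqref{mono} with each of the radii $2^jr$ and average over $j$.
\end{proof}

Applying the lemma to the finitely many dyadic cubes of side one, we see that $N$ is a bounded function on dyadic cubes. The bound depends on $u$.

Put $c_1=1/(4C_0)$. Fix a large number $N_0=N_0(n,\Lambda)\ge2C_0$, and call a dyadic cube $Q$ \emph{active} if $N(Q)>N_0$. If $N_0$ is large enough, Lemma \ref{log} with $t=K$ gives
\begin{equation}\label{growth}
	m(KQ)-m(Q)\ge2c_1N(Q)\ge\log(8K)\qquad\text{for active }Q.
\end{equation}
By the first inequality here and Harnack's inequality, we may also choose $N_0$ so large that $u$ has a zero in $2KQ$ whenever $Q$ is active.

We begin with cubes of bounded index. The covering argument in the next lemma is of the type used in \cite{HaSi} and \cite{HHL}.

\begin{Lemma}\label{cover}
For each $b\ge1$ there is $\delta=\delta(n,\Lambda,b)\in(0,1)$ with the following property. If $N(Q)\le b$, there is a family $\cT$ of dyadic subcubes of $Q$ with
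\[
	\sum_{R\in\cT}\ell(R)^{n-1}\le2\ell(Q)^{n-1}
\]
such that the sets
\[
	G_R=\Big\{x\in R:|u(x)|+\ell(R)|\nabla u(x)|\ge\delta\sup_{3R}|u|\Big\},\qquad R\in\cT,
\]
cover $Q$ up to an $\HH$-null set. Moreover, for each dyadic $P\subset Q$ there is $R\in\cT$ with $P\subset R$ and $P\cap G_R\ne\emptyset$.
\end{Lemma}

\begin{proof}
We claim that, for some $\delta$, the set $Q\setminus G_Q$ is always covered by finitely many dyadic cubes $Q_i\subset Q$ with $\sum\ell(Q_i)^{n-1}\le\frac12\ell(Q)^{n-1}$. Normalize so that $Q=Q_0$ and $\sup_{3Q}|u|=1$. Then $\sup_Q|u|\ge e^{-b}$. Suppose the claim fails with $\delta=1/j$ for a normalized solution $u_j$ with coefficients $A_j$. Along a subsequence, $A_j$ converges uniformly, and $u_j$ converges locally in $C^1$, in the interior of $3Q$, to a nonzero solution $v$ of an equation of the form \eqref{eq}.

The compact set $\{v=|\nabla v|=0\}\cap\overline Q$ is $\HH$-null. So it can be covered by finitely many open balls whose radii $r_i$ have $\sum r_i^{n-1}$ as small as we like. The part of each ball in $Q$ is covered by at most $2^n$ dyadic cubes of side at most $4r_i$. On the rest of $\overline Q$, the function $|v|+|\nabla v|$ has a positive minimum. For large $j$ this contradicts the choice of $u_j$, and the claim follows.

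We may replace the $Q_i$ by the maximal dyadic cubes contained in their union, since this does not increase $\sum\ell(Q_i)^{n-1}$. As $N(Q_i)\le b$, the construction can be repeated in each $Q_i$, and so on. Let $\cT$ consist of $Q$ and all the cubes obtained. The cubes of the $k$th generation satisfy $\sum\ell(R)^{n-1}\le2^{-k}\ell(Q)^{n-1}$. A point of $Q$ lying in no $G_R$ belongs to a cube of every generation, so these points form an $\HH$-null set. Finally, given $P$, let $R$ be the smallest member of $\cT$ containing it. By maximality, $P$ is not covered by the cubes of the next generation in $R$, so it meets $G_R$.
\end{proof}

\begin{Lemma}\label{upper}
In the situation of Lemma \ref{cover},
\[
	\sum_{P\subset Q,\ P\text{ active}}\ell(P)^{n-1}+\HH(\{u=0\}\cap Q)\le C_b\,\ell(Q)^{n-1},
\]
and for each $R\in\cT$,
\begin{equation}\label{half}
	\int_{G_R}\bigg(\frac{\sup_{3R}|u|}{|u|}\bigg)^{1/2}dx\le C_b\,\ell(R)^n.
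\end{equation}
\end{Lemma}

\begin{proof}
Fix $R\in\cT$, and normalize so that $\ell(R)=1$ and $\sup_{3R}|u|=1$. Then $\|u\|_{C^{1,1/2}(2R)}\le C$. Divide $R$ into dyadic cubes of a small side $s_0=s_0(n,\Lambda,b)$, and let $R'$ be one of them which meets $G_R$. If $s_0$ is small, then either $|u|\ge\delta/4$ on $R'$, or there is a unit vector $e$ with $\partial_eu\ge\delta/4$ on $R'$. In the second case, the zeros in $R'$ lie on a graph with Lipschitz constant at most $C/\delta$, and integrating first in the direction $e$ gives $\int_{R'}|u|^{-1/2}\le C_b$. This proves \eqref{half}, and also $\HH(\{u=0\}\cap G_R)\le C_b\ell(R)^{n-1}$.

Next let $P\subset R'$ be dyadic with side $s$, and let $p$ be the first order Taylor polynomial of $u$ at its center. Then
\[
	\sup_P|p|\ge\delta s/8,\qquad\sup_{3P}|p|\le3\sup_P|p|,\qquad\sup_{3P}|u-p|\le Cs^{3/2}.
\]
For small $s_0$ it follows that $m(3P)-m(P)\le\log4<N_0$. So $R'$ contains no active cube. Hence at most $C_b$ active subcubes of $R$ meet $G_R$. Summing over $R\in\cT$ and using Lemma \ref{cover} completes the proof.
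\end{proof}

We now define the sum on which the argument is based. Let $\cD$ be the family of dyadic cubes $Q$ with $LQ\subset LQ_0$. It contains $Q_0$. Since $L=15K+L/2$, it has the following property for dyadic cubes $P$:
\begin{equation}\label{closed}
	Q\in\cD,\quad P\subset15KQ,\quad\ell(P)\le\ell(Q)/2\quad\Longrightarrow\quad P\in\cD.
\end{equation}
Let $\cA$ be the family of active cubes in $\cD$, and set
\[
	T=\sum_{Q\in\cA}\ell(Q)^{n-1}.
\]
Lemma \ref{upper}, applied to the dyadic cubes of side one, shows that $T<\infty$. For $Q\in\cD$, put
\[
	N^*(Q)=\max\big\{N(P):P\subset15KQ\text{ dyadic},\ \ell(P)=\ell(Q)/2\big\}.
\]
Any two of these cubes $P$ are joined by a chain of touching cubes with at most $L$ steps. So by \eqref{step},
\begin{equation}\label{chain}
	m(15KQ)-m(Q)\le LN^*(Q).
\end{equation}

The following lower bound is standard.

\begin{Lemma}\label{lower}
If $Q\in\cD$, $N^*(Q)\le b$, and $u$ has a zero in $2KQ$, then
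\[
	\HH(\{u=0\}\cap5KQ)\ge c_b\,\ell(Q)^{n-1}.
\]
\end{Lemma}

\begin{proof}
Normalize so that $\ell(Q)=1$ and $\sup_{5KQ}|u|=1$. By \eqref{chain}, $\sup_Q|u|\ge e^{-Lb}$. Since $u$ has a zero in $2KQ$, Harnack's inequality for $(\sup_{3KQ}u)-u$ gives $\sup_{2KQ}|u|\le C\sup_{3KQ}u$. The same holds for $-u$. So both $u$ and $-u$ exceed $c_b$ somewhere in $3KQ$. By the gradient estimate, $4KQ$ contains two balls of equal radius $c_b$ on which $u$ has opposite signs. Each segment joining corresponding points of these balls contains a zero. Projecting along these segments gives the bound.
\end{proof}

We turn to cubes of large index. Put
\[
	\omega=(15K)^n,\qquad\kappa=4^{n+1}\omega^2,
\]
and call $Q\in\cA$ \emph{stable} if $N^*(Q)\le\kappa N(Q)$.

Let $Q$ be stable. By a partition of $3KQ$ we mean a family $\cP$ of disjoint dyadic cubes in $3KQ$, of side at most $\ell(Q)/2$, such that $\Gamma\cap3KQ$ is covered by finitely many of them for almost every line $\Gamma$ parallel to a coordinate axis. Define a function $f_\cP$ by letting its value on $P\in\cP$ be the point nearest to $m(P)$ in the interval
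\[
	\big[\,m(KQ)-2c_1N(Q),\ m(KQ)-c_1N(Q)\,\big].
\]
Let $\Var(f_\cP,\Gamma)$ be the sum of the absolute values of its jumps along $\Gamma\cap3KQ$. Let $\Var(f_\cP)$ be the integral of this quantity over the lines in a coordinate direction, with respect to Lebesgue measure on $\R^{n-1}$, summed over the $n$ directions.

\begin{Lemma}\label{var}
There is $N_1=N_1(n,\Lambda)$ such that, if $Q$ is stable and $N(Q)\ge N_1$, then every partition $\cP$ of $3KQ$ satisfies
\[
	\Var(f_\cP)\ge c\,N(Q)\,\ell(Q)^{n-1}.
\]
\end{Lemma}

\begin{proof}
Write $N=N(Q)$. After a dilation and multiplication of $u$ by a constant, \eqref{growth} and \eqref{chain} allow us to assume
\begin{equation}\label{norm}
	\ell(Q)=1,\qquad m(KQ)=c_1N,\qquad m(Q)\le-c_1N,\qquad m(15KQ)\le L\kappa N.
\end{equation}
Then $f=f_\cP$ takes values in $[-c_1N,0]$. Let $E=\{x\in3KQ:|u(x)|\ge1\}$. We first show that $|E|\ge c$.

Suppose $|E|\le\frac12k^{-n}$ for a positive integer $k$. Put $m_j=m((K+2j/k)Q)$ for $0\le j\le k$. For $j<k$, choose a cube $R\subset(K+2j/k)Q$ of side $1/k$ with $m(R)=m_j$. Then $m(3R)\le m_{j+1}$, and \eqref{prop} with $F=R\setminus E$ gives
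\[
	m_j\le(1-\gamma)m_{j+1}+C\le(1-\gamma/2)m_{j+1}.
\]
The last step holds for large $N_1$, because $m_{j+1}\ge c_1N$. Therefore $c_1N\le(1-\gamma/2)^kL\kappa N$. This is false for some $k=k(n,\Lambda)$, so $|E|\ge c$.

Now $f=0$ almost everywhere on $E$, and $f=-c_1N$ almost everywhere on $Q$. Passing from $x$ to $y$ by changing one coordinate at a time, we obtain
\[
	c_1N|E|\le\int_{3KQ}\int_{3KQ}|f(x)-f(y)|\,dx\,dy\le(3K)^{n+1}\Var(f).\qedhere
\]
\end{proof}

We apply this lemma to two different partitions. The first is given by a stopping time.

\begin{Lemma}\label{linear}
We have $N(Q_0)\le C(1+T)$.
\end{Lemma}

\begin{proof}
We may assume $N(Q_0)>\max(N_0,N_1)$. If $Q\in\cA$ is not stable, then by \eqref{closed} there is $P\in\cA$ of half its side with $N(P)>\kappa N(Q)$. Start from $Q_0$ and repeat this step. Since $N$ is bounded and $\kappa\ge2^{n-1}$, we arrive at a stable cube $Q$ with
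\[
	N(Q)\ge\ell(Q)^{n-1}N(Q)\ge N(Q_0).
\]

Consider only the dyadic cubes in $3KQ$ of side at most $\ell(Q)/2$. They all belong to $\cD$. Let $\cP$ consist of the maximal inactive ones, and let $k(\Gamma)$ be the number of active ones which meet a line $\Gamma$ parallel to an axis. In each coordinate direction, the integral of $k(\Gamma)$ is at most $T$. In particular $k(\Gamma)$ is finite for almost every $\Gamma$. Fix such a line which meets $3KQ$. The active cubes and the cubes of $\cP$ which meet $\Gamma$ are the inner vertices and the leaves of $6K$ finite binary trees. So $\Gamma\cap3KQ$ is covered by $6K+k(\Gamma)$ cubes of $\cP$, and $\cP$ is a partition.

Let $P,P'\in\cP$ be consecutive along $\Gamma$, with $\ell(P)=2^d\ell(P')$ and $d\ge0$. By \eqref{step}, $m(P')\le m(P)+N_0$. Let $P''\subset P$ be the dyadic cube of side $\ell(P')$ which is next to $P'$ along $\Gamma$. All dyadic subcubes of $P$ are inactive, so \eqref{step} also gives
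\[
	m(P)\le m(P'')+dN_0\le m(P')+(d+1)N_0.
\]
Thus the jump of $f_\cP$ is at most $(d+1)N_0$ in absolute value. The $d$ proper ancestors of $P'$ of side at most $\ell(P)$ are active and disjoint from $P$. Each of them meets $\Gamma$ in an interval having the point of this jump as an endpoint. An interval has two endpoints, so the sum of the numbers $d$ along $\Gamma$ is at most $2k(\Gamma)$. Hence
\[
	\Var(f_\cP,\Gamma)\le N_0\big(6K+3k(\Gamma)\big).
\]
Integration gives $\Var(f_\cP)\le C(1+T)$, and Lemma \ref{var} finishes the proof.
\end{proof}

The second partition consists of cubes of equal size. Define the weight
\[
	w(Q)=\ell(Q)^{n-1}N(Q)^{1/2}.
\]

\begin{Lemma}\label{gain}
There are a positive integer $k$ and a number $N_2\ge1$, depending only on $n$ and $\Lambda$, with the following property. If $Q$ is stable and $N(Q)\ge N_2$, then the active cubes $P\subset3KQ$ of side $2^{-k}\ell(Q)$ satisfy
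\[
	\sum_Pw(P)\ge4\omega\,w(Q).
\]
\end{Lemma}

\begin{proof}
Write $N=N(Q)$ and assume \eqref{norm}. We will choose $k$ large, and then $N_2\ge\max(N_1,k)$ large. The constants $c,C$ do not depend on these choices.

Let $s=2^{-k}$, let $\cP$ consist of all dyadic cubes of side $s$ in $3KQ$, and let $f=f_\cP$. Let $\cP'$ be the set of $P\in\cP$ which share a face with some $P'\in\cP$ on which $f$ is strictly larger. For such a pair, the jump of $f$ is at most $m(P')-m(P)\le N(P)$. So Lemma \ref{var} gives
\begin{equation}\label{total}
	s^{n-1}\sum_{P\in\cP'}N(P)\ge cN.
\end{equation}
For such a pair we also have $m(P')>-c_1N$, and hence $m(P)\ge-c_1N-N(P)$. Apply Lemma \ref{log} with $t=2^k\ge K$. Since $2tP\subset15KQ$, we get
\[
	N(P)\le C_0+C_0\frac{(L\kappa+c_1)N+N(P)}{k\log2}.
\]
For large $k$, and $N\ge k$, it follows that
\begin{equation}\label{each}
	N(P)\le CN/k\qquad\text{for }P\in\cP'.
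\end{equation}

The inactive cubes contribute at most $(3K)^nN_0/s$ to the left side of \eqref{total}. If $N_2$ is large in terms of $k$, we may discard them at the cost of halving $c$. By \eqref{each}, the remaining cubes satisfy
\[
	\sum_Pw(P)\ge(CN/k)^{-1/2}\,s^{n-1}\sum_PN(P)\ge c\,k^{1/2}N^{1/2}.
\]
It remains to choose $k$ with $ck^{1/2}\ge4\omega$.
\end{proof}

From now on, put $b=\kappa N_2$. The next proposition compares $T$ with any measure which is understood on cubes of bounded index.

\begin{Proposition}\label{compare}
Let $\mu$ be a Borel measure on $LQ_0$, and let $a>0$.
\begin{enumerate}
\item[(i)] If $\mu(5KQ)\ge a\,\ell(Q)^{n-1}$ for every $Q\in\cA$ with $N^*(Q)\le b$, then
\[
	aT\le C\mu(LQ_0).
\]
\item[(ii)] If $\mu$ vanishes on $\HH$-null sets, and $\mu(P)\le a\,\ell(P)^{n-1}$ for every inactive dyadic cube $P\subset Q_0$, then
\[
	\mu(Q_0)\le a(1+2T).
\]
\end{enumerate}
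\end{Proposition}

\begin{proof}
For (i), let $S=\sum_{Q\in\cA}w(Q)$. This is finite, because $T$ is finite and $N$ is bounded. Split $\cA$ into the cubes which are not stable, the stable cubes with $N(Q)\ge N_2$, and the family $\cM$ of stable cubes with $N(Q)<N_2$.

If $Q$ is not stable, there is $P\in\cA$ in $15KQ$, of side $\ell(Q)/2$, with
\[
	w(P)\ge2^{1-n}\kappa^{1/2}w(Q)=4\omega\,w(Q).
\]
A given $P$ lies in $15KQ$ for at most $\omega$ dyadic cubes $Q$ of a given side. So the first class contributes at most $S/4$ to $S$. The cubes produced by Lemma \ref{gain} also belong to $\cA$, by \eqref{closed}. The same count therefore shows that the second class contributes at most $S/4$. Consequently,
\begin{equation}\label{absorb}
	T\le S\le2\sum_{Q\in\cM}w(Q)\le2N_2^{1/2}\sum_{Q\in\cM}\ell(Q)^{n-1}.
\end{equation}

Every $Q\in\cM$ has $N^*(Q)\le b$. Go through $\cM$ in order of decreasing side, and select $Q$ if $5KQ$ is disjoint from $5KQ'$ for each previously selected $Q'$. Call the selected cubes $R_j$. Every $Q\in\cM$ satisfies $Q\subset15KR_j$ and $\ell(Q)\le\ell(R_j)$ for some $j$. For fixed $j$, at most $\omega$ of these cubes have side $\ell(R_j)$. The others are active subcubes of the $2^n\omega$ cubes which define $N^*(R_j)$. So by Lemma \ref{upper},
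\[
	\sum_{Q\in\cM}\ell(Q)^{n-1}\le C\sum_j\ell(R_j)^{n-1}\le\frac Ca\sum_j\mu(5KR_j)\le\frac Ca\,\mu(LQ_0).
\]
With \eqref{absorb}, this proves (i).

For (ii), note that all dyadic subcubes of $Q_0$ belong to $\cD$. Since $T<\infty$, the points of $Q_0$ which lie in active cubes of every size form an $\HH$-null set. The rest of $Q_0$ is covered by its maximal inactive subcubes. Each of these is $Q_0$ itself or a child of an active cube $Q$, and the children $P$ of $Q$ satisfy $\sum\ell(P)^{n-1}=2\ell(Q)^{n-1}$.
\end{proof}

By Lemmas \ref{lower} and \ref{upper}, both parts apply to the restriction of $\HH$ to $\{u=0\}$. Thus
\begin{equation}\label{nodalT}
	T\le C\,\HH(\{u=0\}\cap LQ_0),\qquad\HH(\{u=0\}\cap Q_0)\le C(1+T).
\end{equation}
Lemma \ref{linear} now gives
\begin{equation}\label{cube}
	m(3Q_0)-m(Q_0)\le C+C\,\HH(\{u=0\}\cap LQ_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{pde}]
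Take a grid of cubes $Q$ whose side depends only on $n$ and is so small that $L^2Q$ has diameter less than $1/2$. Any point of $B(0,2)$ is joined to the origin by a chain of at most $C$ touching cubes of the grid, each meeting $B(0,2)$. Each cube of the chain lies in the triple of the preceding one. Rescaling \eqref{cube} to these cubes and adding gives the first assertion.

Suppose $u(0)=0$, and rescale the cube containing the origin to $Q_0$. If $N^*(Q_0)\le N_0$, then Lemma \ref{lower} gives the second assertion. Otherwise $\cA$ contains a cube of side $1/2$. Then $T\ge2^{1-n}$, and we use \eqref{nodalT}.
\end{proof}

We return to eigenfunctions, and constants may now depend on $(M,g)$. Let $\widetilde M$ be the double of $M$, with the smooth structure defined by boundary normal coordinates and with the reflected metric. If $\partial M$ is empty, take $\widetilde M=M$. Extend $\phi$ by odd reflection in the Dirichlet case and by even reflection in the Neumann case. The metric is Lipschitz. The extended function is $C^1$ and is smooth up to $\partial M$ from either side, so it is $C^{1,1}$.

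Fix a finite atlas of relatively compact charts, consisting of interior charts and reflected boundary normal charts. In each chart,
\begin{equation}\label{chart}
	\dv(A\nabla\phi)+\lam J\phi=0,\qquad J=(\det g_{ij})^{1/2},\quad A=(Jg^{ij}),
\end{equation}
in the weak sense. By unique continuation, $\phi$ does not vanish on any nonempty open set. Let $\widetilde Z$ be the zero set of $\phi$ in $\widetilde M$. It consists of $Z$, the mirror image of $Z$, and a subset of $\partial M$.

\begin{proof}[Proof of Theorem \ref{local}]
Write $\widetilde B$ for balls in $\widetilde M$, and choose $r_0$ so that every ball of radius $4r_0$ lies in one chart. By \eqref{chart}, the function $U(y,t)=\phi(y)e^{t\sqrt\lam}$ solves an equation of the form \eqref{eq} in $n+1$ variables, with block diagonal matrix $\operatorname{diag}(A,J)$. In this proof, $L$ denotes the constant for dimension $n+1$.

Take a grid of coordinate cubes $Q$ of side $\sigma=cr$, with $c$ so small that $L^2Q$ has diameter less than $r/2$ in $\widetilde M$ whenever $Q$ meets $B(x,2r)$. For such $Q$, apply \eqref{cube} to $U$, rescaled to $Q\times[0,\sigma)$. The zero set of $U$ is $\widetilde Z\times\R$, so
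\[
	\log\frac{\sup_{3Q}|\phi|}{\sup_Q|\phi|}+\sigma\lam^{1/2}\lesssim1+\sigma^{1-n}\,\HH\big(\widetilde Z\cap\widetilde B(x,3r)\big).
\]
Both terms on the left are nonnegative. Any point of $B(x,2r)$ is joined to $x$ by a chain of at most $C$ touching cubes of this kind, the first of which lies in $\widetilde B(x,r)$. The folding map $\widetilde M\to M$ preserves $|\phi|$ and does not increase distances. Hence the supremum of $|\phi|$ over the first cube is at most $\sup_{B(x,r)}|\phi|$, and
\[
	\HH\big(\widetilde Z\cap\widetilde B(x,3r)\big)\lesssim\HH\big(Z\cap B(x,3r)\big)+r^{n-1}.
\]
Adding the inequalities along the chain proves the theorem.
\end{proof}

This recovers \eqref{yau}. Indeed, taking $r=r_0$ gives $\lam^{1/2}\lesssim\HH(Z)+1$, which suffices for all but finitely many eigenvalues. For the remaining ones, apart from the first Dirichlet eigenvalue, each eigenfunction has opposite signs on two small balls inside some interior coordinate ball. This persists for nearby elements of the eigenspace, so projection as in Lemma \ref{lower} gives a locally uniform lower bound for $\HH(Z)$. The unit spheres of these eigenspaces are compact, and \eqref{yau} follows.

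It remains to compare $T$ with $I(\phi)$. Let $\rho=\eps\lam^{-1/2}$, where $\eps>0$ will be chosen small, depending only on $(M,g)$. The positive eigenvalues are bounded away from zero, so $\rho\lesssim\eps$. Consider a coordinate cube $x_0+\rho Q_0$ whose dilate by the factor $3L^2$ lies in its chart, and set
\[
	\psi(y)=\phi(x_0+\rho y),\qquad W(y)=\rho^2|\nabla^2\phi|(x_0+\rho y).
\]
With the coefficients rescaled in the same way, $\dv(A\nabla\psi)+\eps^2J\psi=0$.

Let $G$ be the inverse of $-\dv(A\nabla\,\cdot\,)$ on $3L^2Q_0$ with zero boundary values. It is bounded on $L^\infty$. So for small $\eps$, the equation $h=1+\eps^2G(Jh)$ has a solution with $1/2\le h\le2$. By the interior estimate, $|\nabla h|\le C$ on $2L^2Q_0$. Since $h$ and $\psi$ solve the same equation, the quotient
\[
	u=\psi/h
\]
satisfies $\dv(h^2A\nabla u)=0$ there. This is an equation of the form \eqref{eq}, with $\Lambda$ independent of $\lam$ and $\eps$. We use the preceding notation for this function $u$. In particular, $N_0$ and $b$ do not depend on $\eps$. Define the measure
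\[
	d\mu=(W/|\psi|)^{1/2}\,dy.
\]

\begin{Lemma}\label{hessian}
If $\eps$ is small enough, then
\[
	T\lesssim\mu(LQ_0),\qquad\mu(Q_0)\lesssim1+T.
\]
\end{Lemma}

\begin{proof}
The constants in this proof do not depend on $\eps$. Write $D$ for coordinate derivatives in $y$. The Christoffel symbols are bounded, so almost everywhere
\begin{equation}\label{chris}
	W\lesssim|D^2\psi|+\rho|D\psi|,\qquad|D^2\psi|\lesssim W+\rho|D\psi|.
\end{equation}
For any cube $R$ with $3R\subset L^2Q_0$, the interior and boundary Schauder estimates \cite[Chapter 6]{GT}, applied on each side of $\partial M$, give
\begin{equation}\label{schauder}
	\ell(R)|D\psi|+\ell(R)^2|D^2\psi|+\ell(R)^2W\lesssim\sup_{3R}|\psi|\qquad\text{a.e. on }R.
\end{equation}
We check the two hypotheses of Proposition \ref{compare}.

Let $P\subset Q_0$ be inactive, and let $\cT$ be the family given by Lemma \ref{cover} for $P$, with $N_0$ in place of $b$. Since $|\psi|$ and $|u|$ are comparable, \eqref{schauder} and \eqref{half} give $\mu(G_R)\lesssim\ell(R)^{n-1}$ for $R\in\cT$. Summing over $R$, we get $\mu(P)\lesssim\ell(P)^{n-1}$. As $\mu$ is absolutely continuous, part (ii) of the proposition applies.

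Now let $Q\in\cA$ with $N^*(Q)\le b$. We show that $\mu(KQ)\ge c\,\ell(Q)^{n-1}$. Replacing $\rho$ by $\rho\ell(Q)$ dilates $Q$ to unit size and divides $\mu(KQ)$ by $\ell(Q)^{n-1}$. So we may assume $\ell(Q)=1$, and also $\sup_{KQ}|\psi|=1$. By \eqref{chain} and \eqref{schauder}, both $|D\psi|$ and $W$ are at most $C$ on $KQ$. By \eqref{growth} and the bounds on $h$, we have $\sup_Q|\psi|\le1/(2K)$. On the other hand, every affine function $p$ satisfies $\sup_{KQ}|p|\le K\sup_Q|p|$. It follows that
\[
	\sup_{KQ}|\psi-p|\ge\frac1{2K+2}
\]
for every affine $p$. The Sobolev and Poincar\'e inequalities and \eqref{chris} then give
\[
	1\lesssim\|D^2\psi\|_{L^n(KQ)}\lesssim\|W\|_{L^n(KQ)}+\eps.
\]
For small $\eps$ the last term can be absorbed. Since $W\le C$ and $|\psi|\le1$ on $KQ$,
\[
	1\lesssim\int_{KQ}W^n\,dy\lesssim\int_{KQ}W^{1/2}\,dy\le\mu(KQ).
\]
So part (i) of the proposition applies as well.
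\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eps$ as in Lemma \ref{hessian}. Combining that lemma with \eqref{nodalT} gives
\[
	\mu(Q_0)\lesssim1+\HH(\{\psi=0\}\cap LQ_0),\qquad\HH(\{\psi=0\}\cap Q_0)\lesssim1+\mu(LQ_0).
\]
In terms of the cube $R=x_0+\rho Q_0$ in $\widetilde M$, these inequalities read
\begin{align*}
	\int_R\bigg(\frac{|\nabla^2\phi|}{|\phi|}\bigg)^{1/2}dV&\lesssim\rho^{n-1}+\HH(\widetilde Z\cap LR),\\
	\HH(\widetilde Z\cap R)&\lesssim\rho^{n-1}+\int_{LR}\bigg(\frac{|\nabla^2\phi|}{|\phi|}\bigg)^{1/2}dV.
\end{align*}
If $\eps$ is small, $\widetilde M$ can be covered by at most $C\rho^{-n}$ such cubes $R$, with the cubes $LR$ having bounded overlap. The integrand is invariant under reflection, and
\[
	\HH(Z)\le\HH(\widetilde Z)\le2\HH(Z)+\HH(\partial M).
\]
Since $\rho^{-1}+\HH(\partial M)\lesssim\lam^{1/2}$, summing over the cubes yields
\[
	I(\phi)\lesssim\lam^{1/2}+\HH(Z),\qquad\HH(Z)\lesssim\lam^{1/2}+I(\phi).
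\]
In the first inequality, the term $\lam^{1/2}$ is absorbed by \eqref{yau}, which was proved above. In the second, it is absorbed because $|\nabla^2\phi|\ge n^{-1/2}\lam|\phi|$.
\end{proof}

\begin{Remark}
The linear dependence on the doubling index in Theorems \ref{local} and \ref{pde} cannot be improved. This is shown by the harmonic polynomials $\operatorname{Re}(x_1+ix_2)^k$, and by small balls about the center of the unit disc for eigenfunctions with angular factor $\cos k\theta$. Integrating Theorem \ref{local} over $x$, with $r=\lam^{-1/2}$, gives
\[
	\lam^{1/2}\int_M\beta(x,\lam^{-1/2})\,dV\lesssim\HH(Z)
\]
for large $\lam$ in every dimension. On closed surfaces, a bound of this form is due to Roy-Fortin \cite{RF}.
\end{Remark}

\end{document}
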